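# Optimal $C^{1,1}$ regularity for fully nonlinear two-phase and free transmission problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove interior $C^{1,1}$ estimates, in every dimension, for a class of convex fully nonlinear equations $F(D^2u,u,x)=0$ in which $F$ is monotone, and possibly discontinuous, in $u$. The result covers $G(D^2u)=f(u)$ for every bounded nondecreasing $f$, when $G$ is a Pucci operator or a convex operator whose recession function is differentiable away from the origin. For these operators it answers a question of Figalli and Shahgholian and gives optimal regularity in the two-phase obstacle problem. It also gives $C^{1,1}$ regularity in the free transmission problem of Pimentel and Santos for ordered, nearby operators, with no density assumption. A Lyapunov function built from minors of the Hessian replaces the Alt–Caffarelli–Friedman formula.

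## 1. Introduction

Our two model problems are

$$G(D^2u)=f(u),\qquad f\text{ bounded and nondecreasing},\tag{1.1}$$

and the free transmission problem

$$F_1(D^2u)=g\ \text{ in }\{u>0\},\qquad F_2(D^2u)=g\ \text{ in }\{u<0\}.\tag{1.2}$$

For $f(u)=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}}$ with $\lambda_\pm\ge0$, equation (1.1) is the two-phase obstacle problem. In both problems $D^2u$ can jump, so $C^{1,1}$ is the best possible regularity.

### Previous results

For $G=\Delta$, Uraltseva [U] proved $C^{1,1}$ regularity for the two-phase obstacle problem, and Shahgholian [Sh] treated general monotone $f$. Both proofs use the monotonicity formula of Alt, Caffarelli and Friedman [ACF]. Without monotonicity of $f$ the result is false [AW].

For convex nonlinear operators, $C^{1,1}$ estimates are known in obstacle-type problems where $D^2u$ is bounded a priori outside one phase; see Figalli–Shahgholian [FS1] and Indrei–Minne [IM], following [ALS]. For (1.1) the known estimate is $D^2u\in\mathrm{BMO}$ [CH]. Figalli and Shahgholian [FS2, §4.3] pose the problem of treating equations $F(D^2u,u)=0$ with $F_u\le0$. For (1.1) they ask for the "last step" from BMO to $L^\infty$.

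For (1.2), Pimentel and Święch [PSw] construct $W^{2,q}$ solutions when $F_1,F_2$ are close to a convex operator. Estimates in $C^{1,\text{Log-Lip}}$ are known under near-convexity conditions; see the survey [BPU]. The $C^{1,1}$ estimate of Pimentel and Santos [PS] assumes that $\{u<0\}$ has small density at every free boundary point. This excludes sign changes, because the density is at least $1/2$ at a boundary point touched by a ball contained in $\{u<0\}$.

### Results

Let $n\ge2$. For symmetric matrices write $A:M=\operatorname{tr}(AM)$ and $|M|^2=M:M$. Let $\mathcal M^+(M)$ and $\mathcal M^-(M)$ be the maximum and minimum of $A:M$ over $\lambda I\le A\le\Lambda I$. We call $G$ *elliptic* if
$$\mathcal M^-(N)\le G(M+N)-G(M)\le\mathcal M^+(N).$$

Fix a convex, elliptic, positively $1$-homogeneous operator $F_0$ whose subdifferential satisfies

$$(A-B)P=0\quad\text{whenever }F_0(P)=0\text{ and }A,B\in\partial F_0(P).\tag{H}$$

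Condition (H) holds if $F_0$ is differentiable away from $0$. Such operators are dense among convex homogeneous uniformly elliptic operators: average over linear maps of the space of symmetric matrices that are close to the identity. Condition (H) also holds for $\mathcal M^+$, since every maximizing $A$ satisfies $AP=\Lambda P^+-\lambda P^-$.

**Theorem 1.** *Let $F_0$ satisfy (H) and let $\alpha\in(0,1)$. There are $\varepsilon_0,C>0$, depending only on $n,\lambda,\Lambda,\alpha,F_0$, with the following property. Let $F(M,t,x)$ be convex and elliptic in $M$ and nonincreasing in $t$. Assume that, for some $\kappa\ge0$ and all values of the arguments,*

* *$|F(M,t,x)-F_0(M)|\le\varepsilon_0|M|+\kappa$;*
* *$M\mapsto F(M,t,x)-F(M,s,x)$ is $\varepsilon_0$-Lipschitz;*
* *$|F(M,t,x)-F(M,t,y)|\le\kappa|x-y|^\alpha$.*

*If $u\in W^{2,n}_{\rm loc}(B_1)$ satisfies $F(D^2u,u,x)=0$ a.e. in $\{\nabla u\ne0\}$, then*
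$$\|D^2u\|_{L^\infty(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\kappa\big).$$

The constant $\kappa$ need not be small, and no continuity in $t$ is assumed. Concave operators are covered by passing to $-u$.

For convex elliptic $G$, let $G^*(M)=\lim_{s\to\infty}G(sM)/s$. The limit is uniform on the unit sphere, so $|G(M)-G^*(M)|\le\varepsilon|M|+C_\varepsilon$ for every $\varepsilon>0$. Theorem 1 with $F_0=G^*$ therefore gives the following result, which has no smallness hypothesis.

**Corollary 2.** *Let $G$ be convex and elliptic, with $G^*$ satisfying (H). Every $W^{2,n}_{\rm loc}$ solution of (1.1) is $C^{1,1}_{\rm loc}$. If $G=G^*$, for example if $G=\mathcal M^+$, then*
$$\|D^2u\|_{L^\infty(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty}\big).$$

Since $\nabla u=0$ a.e. on $\{u=0\}$, we may also take $F=F_1-g$ for $t\ge0$ and $F=F_2-g$ for $t<0$.

**Corollary 3.** *Let $F_1\le F_2$ be convex and elliptic, and let $g\in C^\alpha$. Suppose that $F_0=F_1^*$ satisfies (H) and that $F_2-F_1$ is $\varepsilon_0/2$-Lipschitz. Then every $W^{2,n}_{\rm loc}$ solution of (1.2) is $C^{1,1}_{\rm loc}$.*

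The ordering cannot be dropped. For linear operators we also determine the dimensions in which a uniform gradient estimate survives without ordering or closeness.

**Theorem 4.** *Consider $W^{2,n}_{\rm loc}$ solutions of (1.2), where $F_i(M)=A_i:M$, $\lambda I\le A_i\le\Lambda I$ and $g\in L^\infty$.*

1. *If $n\le3$, all solutions are $C^{1,\gamma}_{\rm loc}$ for some $\gamma=\gamma(\lambda,\Lambda)>0$.*
2. *If $n=2$, there are $A_1,A_2$ arbitrarily close to $I$ and a solution with $g=0$ that is not $C^{1,1}$.*
3. *If $n=4$, there are $\lambda,\Lambda$ for which the conclusion of part 1 fails for every $\gamma>0$.*

Part 3 is a direct consequence of a construction of Fernández-Real [FR].

We do not know whether (H) can be removed from Corollary 2; it generally fails for a maximum of finitely many linear operators. We also do not know whether the closeness assumption can be removed from Corollary 3.

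### Idea of the proof

As in [ASW, ALS, FS1], we follow the Hessian $P$ of a quadratic approximation of $u$ across scales. At scales where $\nabla u(0)$ is negligible, the jumps of $F$ make $P$ drift. The linearized operator changes with $P$, so there is no fixed norm adapted to this drift. However, the drift decreases the absolute value of the product of the nonzero eigenvalues of $P$, whatever the linearized operator is. In Section 3 we turn this fact into a Lyapunov function comparable to $|P|$. The construction is inspired by the Margulis functions of homogeneous dynamics [EMM].

At smaller scales the level sets of $u$ are almost parallel planes. There, convexity makes the tangential block of $P$ almost monotone across scales. Together with (H), this bounds $P$ (Section 5).

## 2. Preliminaries

Write $\|g\|_{q,r}=\big(|B_r|^{-1}\int_{B_r}|g|^q\big)^{1/q}$. The letters $p,p',p_k$ denote polynomials of degree at most two, and $P,P',P_k$ denote their Hessians. We put $P[x]=\frac12Px\cdot x$. For a subspace $K$, let $N_K$ be the restriction of the quadratic form $N$ to $K$.

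We write $v\in S(g)$ if $v\in W^{2,n}_{\rm loc}$ satisfies $\mathcal M^-(D^2v)\le g$ and $\mathcal M^+(D^2v)\ge-g$ a.e. We use three groups of standard results.

**(T1)** We use the Aleksandrov–Bakelman–Pucci (ABP) estimate, including its contact-set form, the Krylov–Safonov Hölder estimate, the local maximum principle and the weak Harnack inequality [GT, Ch. 9], [CCKS]. Fix $q_0\in(0,1)$ small enough for the weak Harnack inequality and for Lin's estimate [L], [CC, Prop. 7.4]:
$$\|D^2v\|_{q_0,r/2}\le C\big(r^{-2}\|v\|_{L^\infty(B_r)}+\|g\|_{n,r}\big)\qquad\text{for }v\in S(g).$$

**(T2)** If $G$ is convex and elliptic, $G(0)=0$, and $G(D^2h)=f$ in $B_1$ in the viscosity sense, then
$$\|h\|_{C^{2,\bar\alpha}(B_{1/2})}\le C(\|h\|_\infty+\|f\|_{C^{0,1}}).$$
Here $\bar\alpha>0$ and $C$ depend only on $n,\lambda,\Lambda$ [CC, Chs. 6, 8].

**(T3)** Let $q>n$. Let $G(M,x)$ be convex and elliptic in $M$ and measurable in $x$. Assume $G(0,x)=0$ and $|G(M,x)-G(M,y)|\le\varepsilon|M|$, with $\varepsilon$ small in terms of $n,\lambda,\Lambda,q$. For $g\in L^q$ and continuous boundary data, the equation $G(D^2h,x)=g$ has a solution in $W^{2,q}_{\rm loc}(B_1)\cap C(\overline B_1)$, and
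$$\|h\|_{W^{2,q}(B_s)}\le C_{s,q}(\|h\|_\infty+\|g\|_{L^q})\qquad(s<1).$$
See [C], [CCKS], [W]. By ABP uniqueness, the estimate applies to all $W^{2,n}_{\rm loc}$ solutions.

The estimate in (T3) also applies when $|G(D^2v)|\le\varepsilon|D^2v|+g$, with $G$ convex and elliptic, $G(0)=0$ and $\varepsilon$ small. Indeed, then $G(D^2v)+B(x):D^2v=\tilde g$ with $|B|\le\varepsilon$ and $|\tilde g|\le g$.

**Lemma 2.1.** *Let $z_j\in S(g_j)$, with $g_j$ bounded in $L^{2n}_{\rm loc}$, and let $z_j\to z$ locally uniformly. Suppose $G$ is uniformly elliptic, $f$ is continuous, and $G(D^2z_j)\to f$ locally in measure. Then $G(D^2z)=f$ in the viscosity sense.*

*Proof.* Let $p$ touch $z$ strictly from below at the center of a small ball $B$. Let $\Gamma_j=\{x\in B:D^2z_j\ge P\}$. ABP gives $\||g_j|+C\|_{L^n(\Gamma_j)}\ge c>0$ for large $j$. By Hölder's inequality, $|\Gamma_j|\ge c'>0$. On $\Gamma_j$ we have $G(P)\le G(D^2z_j)$, so $G(P)\le\sup_Bf$. Now shrink $B$. Touching from above is symmetric. ∎

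The next lemma is the only place where (H) is used.

**Lemma 2.2.** *Let $P\ne0$, $F_0(P)=0$, $A\in\partial F_0(P)$ and $K=\ker P$. For each $\theta>0$ there is $\theta'>0$ with the following property. If $G$ is convex, $|G-F_0|\le\theta'(1+|\cdot|)$, and $M$ and $M+N$ lie within $\theta'$ of $P$, then*
$$|G(M+N)-G(M)-A:N|\le\theta|N|+C|N_K|.$$
*Moreover, $\lambda I\le A\le\Lambda I$ and $A:P=0$.*

*Proof.* We have $G(M+N)-G(M)=B':N$ for a subgradient $B'$ of $G$ at some point of the segment. Passing to the limit in the subgradient inequality shows that $\operatorname{dist}(B',\partial F_0(P))\to0$ uniformly as $\theta'\to0$. For $B\in\partial F_0(P)$, condition (H) says that the symmetric matrix $B-A$ has range in $K$. Hence $|(B-A):N|\le C|N_K|$. The last assertions follow from ellipticity and homogeneity. ∎

**Lemma 2.3.** *Let $\varepsilon$ be small. Suppose $|F_0(D^2u)|\le\varepsilon|D^2u|+g$ and $|u-p|\le E$ in $B_1$, where $F_0(P)=0$. Then there is $p'$ with $F_0(P')=0$ and $|P'-P|\le CE$ such that, for $\rho\le1/4$,*
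$$\|u-p'\|_{L^\infty(B_\rho)}\le C\rho^{2+\bar\alpha}E+C\varepsilon(|P|+E)+C\|g\|_{2n,1}.$$

*Proof.* Subtract the affine part of $p$. By (T3), $\|F_0(D^2u)\|_{2n,1/2}$ is bounded by the last two terms. Solve $F_0(D^2h)=0$ in $B_{1/2}$ with $h=u$ on the boundary. By ABP, the same two terms bound $|u-h|$, and $|h-p|\le E$. Apply (T2) to $h-p$, and let $p'$ be the Taylor polynomial of $h$ at $0$. ∎

## 3. The Lyapunov function

In this section $\lambda I\le A\le\Lambda I$, and constants depend only on $n,\lambda,\Lambda$. Let $\gamma_A$ be the centered Gaussian density with covariance $2A$, and put
$$T_t\psi(x)=\int\psi(x+\sqrt t\,y)\,\gamma_A(y)\,dy .$$
Then $\partial_tT_t\psi=A:D^2T_t\psi$. Define
$$J(P,A,\sigma)=\int_{\{P[y]>\sigma\}}D^2\gamma_A(y)\,dy=D^2T_1\chi_{\{P[\cdot]>\sigma\}}(0).$$
This is continuous where $P\neq0$, because level sets of $P[\cdot]$ are null. Since $\int D^2\gamma_A=0$, Markov's inequality gives
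$$|J(P,A,\sigma)|\le C\min(1,|\sigma|^{-1})\qquad\text{for }|P|=1.\tag{3.1}$$

If $P$ has eigenvalues $\mu_i$, set
$$V_l(P)=\Big(\sum_{i_1<\dots<i_l}\mu_{i_1}^2\cdots\mu_{i_l}^2\Big)^{1/(2l)}\quad(1\le l\le n),\qquad V_{n+1}=0.$$
Thus $V_l^{2l}$ is the sum of the squares of the $l\times l$ minors of $P$. Each $V_l$ is $1$-homogeneous and smooth where it is positive, and $V_l\le V_1=|P|$.

Given weights $c_1=1$ and $c_2,\dots,c_n>0$, put
$$\Phi(P)=\max_l c_lV_l(P).$$
We call $l$ *active* at $P$ if it attains the maximum. An active index satisfies $c_lV_l(P)\ge|P|$. Hence $\Phi$ is Lipschitz and $|P|\le\Phi(P)\le C|P|$.

**Lemma 3.1.** *The weights and constants $c_0,\sigma_0>0$ can be chosen so that*
$$c_lDV_l(P):J(P,A,\sigma)\ge c_0$$
*whenever $|P|=1$, $A:P=0$, $|\sigma|\le\sigma_0$ and $l$ is active at $P$.*

*Proof.* We first show that
$$DV_l(P):J(P,A,0)>0\qquad\text{if }\operatorname{rank}P=l\text{ and }A:P=0.\tag{3.2}$$
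Choose orthonormal coordinates in which $P=\bar P\oplus0$, where a bar denotes the upper left $l\times l$ block. Only one $l\times l$ minor of $P$ is nonzero, so
$$D\log V_l(P):N=l^{-1}\operatorname{tr}(\bar P^{-1}\bar N).$$
Integrating out the last $n-l$ variables shows that $\bar J=J(\bar P,\bar A,0)$, computed in $\mathbb R^l$.

Both $\bar P$ and $\bar J$ are Hessians, so $\operatorname{tr}(\bar P^{-1}\bar J)$ is invariant under linear changes of variables. We may therefore assume that $2\bar A=I$ and $\bar P=\operatorname{diag}(\mu_i)$, with $\mu_i\ne0$ and $\sum\mu_i=0$. For independent standard Gaussians $X_i$,
$$\operatorname{tr}(\bar P^{-1}\bar J)=\sum_i\frac1{\mu_i}\operatorname{Cov}\big(X_i^2,\ \chi_{\{\sum_j\mu_jX_j^2>0\}}\big).$$
Given $X_i^2=s$, the probability of the event is nondecreasing in $s$ if $\mu_i>0$ and nonincreasing if $\mu_i<0$. It is not constant, since some $\mu_j$ has the opposite sign. Every term of the sum is therefore positive, which proves (3.2).

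We now choose the weights inductively. Given $c_l$, consider the compact set
$$Z_l=\{(P,A):|P|=1,\ A:P=0,\ c_lV_l(P)\ge1\}.$$
On $Z_l$ the function $DV_l(P):J(P,A,0)$ is continuous, and by (3.2) it is positive where $V_{l+1}=0$. It therefore has a positive lower bound on $Z_l\cap\{V_{l+1}\le\theta_l\}$ for some $\theta_l>0$. If $l<n$, set $c_{l+1}=c_l/\theta_l$.

If $|P|=1$, $A:P=0$ and $l$ is active, then $(P,A)\in Z_l$ and $V_{l+1}\le\theta_lV_l\le\theta_l$. This proves the lemma for $\sigma=0$. Uniform continuity extends it to small $\sigma$. ∎

**Lemma 3.2.** *Let $P\ne0$, $A:P=0$ and $0<\rho<1$. Let $\phi:\mathbb R\to[-\delta,\delta]$ be nondecreasing, and put*
$$\psi(x)=\phi(P[x]),\qquad Q=\int_{\rho^2}^1D^2T_t\psi(0)\,dt.$$
*If $\phi(|P|\rho^2)-\phi(-|P|\rho^2)\ge\delta/4$, then for every active $l$,*
$$c_lDV_l(P):Q\ge\delta\big(c\log(1/\rho)-C\big).$$

*Proof.* Rescaling the argument of $\phi$, we may assume $|P|=1$. The Stieltjes measure $d\phi$ has mass at most $2\delta$, and it gives mass at least $\delta/4$ to $[-\rho^2,\rho^2]$. The layer-cake formula gives
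$$Q=\int_{\mathbb R}\int_{\rho^2}^1J(P,A,s/t)\,\frac{dt}t\,d\phi(s).$$
Pair the inner integral with $c_lDV_l(P)$. By (3.1), the range $t<|s|/\sigma_0$ contributes at least $-C$. On the remaining range the integrand is at least $c_0/t$, by Lemma 3.1. The result is thus at least $-C$ for all $s$, and at least $2c_0\log(1/\rho)-C$ for $|s|\le\rho^2$. Integrate against $d\phi$. ∎

## 4. Scales at which the gradient is negligible

Let $F(M,t)$ be convex and elliptic in $M$, and suppose that
$$|F(M,t)-F_0(M)|\le\varepsilon(1+|M|),\qquad F(\cdot,t)-F(\cdot,s)\text{ is }\varepsilon\text{-Lipschitz}.\tag{4.1}$$
We call $(F,u)$ *$\varepsilon$-normalized* if in addition $F$ is nonincreasing in $t$, $u\in W^{2,n}_{\rm loc}(B_1)$, $u(0)=0$, and
$$|F(D^2u,u)|\le\varepsilon|x|^\alpha\quad\text{a.e. in }\{\nabla u\ne0\}.$$
For $r\le1$ this property is preserved when $u$ and $F$ are replaced by $r^{-2}u(rx)$ and $F(M,r^2t)$. Since $D^2u=0$ a.e. on $\{\nabla u=0\}$, it implies
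$$|F_0(D^2u)|\le\varepsilon|D^2u|+2\varepsilon\quad\text{a.e. in }B_1.\tag{4.2}$$
In particular $u\in C^1$ for small $\varepsilon$, by (T3). Put $m(r)=r^{-2}\|u\|_{L^\infty(B_r)}$.

**Proposition 4.1.** *There are $\eta,R,\varepsilon_1>0$ with the following property. If $(F,u)$ is $\varepsilon$-normalized, $\varepsilon\le\varepsilon_1$ and $m(1)\le1$, then $m(r)\le R$ for every $r\in(0,1]$ with $|\nabla u(0)|\le\eta r$.*

Let $\delta>0$ be a constant, to be fixed in the next lemma. We say that $(p,E)$ *fits at radius $r$* if
$$|u-p|\le Er^2\quad\text{and}\quad|F(P,u(x))|\le\delta E\qquad\text{in }B_r.$$

**Lemma 4.2.** *There are $\delta,\rho\in(0,1/4)$ and $C_*\ge1$, with $\rho^\alpha\le1/2$, such that the following holds for every $R_0$ and all $\eta$ sufficiently small in terms of $R_0$. Let $(F,u)$ be $\varepsilon$-normalized with $0<\varepsilon\le\eta^2$. Let $(p,E)$ fit at radius $r$, and assume*
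$$|\nabla u(0)|\le\eta r,\qquad m(r)\ge1,\qquad\Phi(P)\le R_0,\qquad\sqrt\varepsilon\,r^\alpha\le E\le\eta.$$
*Then $m(r)\le R_0$, and some $(p',E')$ fits at radius $\rho r$, with $E/2\le E'\le\eta$ and*
$$\Phi(P')+C_*E'\le\Phi(P)+C_*E.\tag{4.3}$$

*Proof.* We will choose $\delta$, then $\rho$, then $C_*$, depending only on $n,\lambda,\Lambda,\alpha$. Suppose there are counterexamples with $\eta_j\to0$, and rescale each of them so that $r=1$. We pass to subsequences without comment.

*Step 1: the limit equation.* We may assume $P_j\to P$. Let $\ell_j$ be the affine part of $p_j$. Then $u_j-\ell_j\to P[\cdot]$ uniformly in $B_1$. By (4.2) and (T3), the convergence also holds in $C^1_{\rm loc}$. Since $u_j(0)=0$ and $\nabla u_j(0)\to0$, we get $\ell_j\to0$. Consequently
$$1\le\lim m_j(1)\le|P|/2\le R_0/2.$$
Thus $m_j(1)\le R_0$ for large $j$, and $|P|\ge2$. Also $F_0(P)=0$, because $|F_j(P_j,0)|\le\delta E_j$. Fix $A\in\partial F_0(P)$ and put $K=\ker P$.

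Define
$$v_j=\frac{u_j-p_j}{E_j},\qquad G_j(N)=\frac{F_j(P_j+E_jN,0)-F_j(P_j,0)}{E_j}.$$
Let $\phi_j$ be the nondecreasing function $-F_j(P_j,\cdot)/E_j$, truncated at $\pm\delta$. The truncation has no effect on the range of $u_j$.

On $\{\nabla u_j\ne0\}$ we have $|F_j(D^2u_j,u_j)|\le\sqrt{\varepsilon_j}E_j$. Almost everywhere on $\{\nabla u_j=0\}$,
$$|F_j(D^2u_j,u_j)|\le\varepsilon_j\le\varepsilon_j|P_j|=\varepsilon_jE_j|D^2v_j|.$$
Together with (4.1), these bounds give
$$|G_j(D^2v_j)-\phi_j(u_j)|\le2\varepsilon_j|D^2v_j|+\sqrt{\varepsilon_j}\quad\text{a.e.}$$
By (T3), $v_j$ is bounded in $W^{2,2n}_{\rm loc}$. Hence $v_j\to v$ locally uniformly, with $|v|\le1$.

The operators $G_j$ converge locally uniformly to a convex elliptic $G$ with $G(0)=0$. By Lemma 2.2,
$$G(N+N')=G(N)+A:N'\qquad\text{whenever }N'_K=0.\tag{4.4}$$
By Helly's theorem, $\phi_j\to\phi$ pointwise. The limit has at most countably many jumps, and level sets of $P[\cdot]$ are null. So $\phi_j(u_j)\to\psi:=\phi(P[\cdot])$ a.e. It follows that $G(D^2v_j)\to\psi$ locally in measure.

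*Step 2: the new polynomial.* Set
$$w=-\int_0^1T_t\psi\,dt,\qquad w_\rho=-\int_{\rho^2}^1T_t\psi\,dt.$$
Then $A:D^2w=\psi-T_1\psi$, so $w\in W^{2,2n}_{\rm loc}$. Both $w$ and $w_\rho$ are invariant under translations along $K$. By (4.4) and Lemma 2.1, the function $h=v-w$ solves $G(D^2h)=T_1\psi$. Therefore $\|h\|_{C^{2,\bar\alpha}(B_{1/2})}\le C$, by (T2).

Let $Q$ be as in Lemma 3.2. The heat kernel bounds give
$$|w-w_\rho|\le\delta\rho^2,\qquad|D^3w_\rho|\le C\delta/\rho,\qquad D^2w_\rho(0)=-Q,\qquad|Q|\le C\delta\log(1/\rho).$$
By (4.4), $G(D^2h(0)-Q)=T_{\rho^2}\psi(0)\in[-\delta,\delta]$.

Let $a\in[-\delta,\delta]$. Add a term $s|x|^2$, with $|s|\le C\delta$, to the quadratic Taylor polynomial of $h+w_\rho$ at $0$, so that the resulting polynomial $\pi$ satisfies $G(D^2\pi)=a$. Then
$$|D^2\pi+Q|\le C,\qquad|v-\pi|\le C(\rho^{\bar\alpha}+\delta)\rho^2\ \text{ in }B_\rho.$$
Fix $\delta$, and require $\rho$ to be small, so that the last bound is at most $\rho^2/4$. For large $j$, the polynomial $p_j'=p_j+E_j\pi$ then satisfies, uniformly in $B_\rho$,
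$$|u_j-p_j'|\le\tfrac12E_j\rho^2,\qquad F_j(P_j',u_j)=E_j\big(a-\phi_j(u_j)+o(1)\big).\tag{4.5}$$

*Step 3: two cases.* Suppose first that $\phi(|P|\rho^2)-\phi(-|P|\rho^2)\ge\delta/4$. Take $a=0$. By (4.5), $(p'_j,E_j')$ fits at radius $\rho$ for some $E_j'=(1+o(1))E_j$.

The oscillation of $F_j(P_j,\cdot)$ is at least $\delta E_j/5$ for large $j$, and at most $2\varepsilon_j(1+R_0)$. Hence $E_j'=O(\eta_j^2)\le\eta_j$.

By Lemma 3.2 we can fix $\rho$ so small that $c_lDV_l(P):D^2\pi\le-1$ for every $l$ active at $P$. For large $j$, an index active at $P_j'$ is also active at $P$. Therefore
$$\Phi(P_j')\le\Phi(P_j)-E_j+o(E_j).$$
This gives (4.3) for large $j$, for any fixed $C_*$.

Suppose instead that $\phi(|P|\rho^2)-\phi(-|P|\rho^2)<\delta/4$. Take $a=\phi(0)$. For large $j$ we have $|u_j|\le|P|\rho^2$ in $B_\rho$. By (4.5), $(p_j',E_j/2)$ fits at radius $\rho$. Moreover,
$$\Phi(P_j')\le\Phi(P_j)+C\log(1/\rho)E_j.$$
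So (4.3) holds with $C_*=2C\log(1/\rho)$.

In both cases the conclusion of the lemma holds for large $j$, a contradiction. ∎

*Proof of Proposition 4.1.* Suppose $|\nabla u(0)|\le\eta r_1$ and $m(r_1)>1$. Rescale at the smallest radius in $[r_1,1]$ at which $m=1$. We may then assume that $m(1)=1$ and $m\ge1$ on $[r_1,1]$.

Apply Lemma 2.3 with $p=0$ and $E=1$. It gives $p'$ with $F_0(P')=0$ and $\Phi(P')\le R_0-1$, where $R_0$ depends only on $n,\lambda,\Lambda$. Fix $\eta\le1/C_*$ as in Lemma 4.2. Then choose a small radius $\theta$, and finally $\varepsilon_1\le\eta^2$, so that Lemma 2.3 and (4.1) make $(p',\eta)$ fit at radius $\theta$.

Now apply Lemma 4.2 successively at the radii $\theta\rho^k\ge r_1$. The bound $\Phi+C_*E\le R_0$ persists by (4.3). The lower bound on $E$ persists because $\rho^\alpha\le1/2$. Hence $m\le R_0$ at all these radii, and $m(r_1)\le\max(\theta^{-2},\rho^{-2}R_0)$. ∎

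## 5. Equations depending measurably on one variable

No monotonicity is needed in this section.

**Proposition 5.1.** *For $\beta\in(0,1)$ there are $\varepsilon_2,C>0$ with the following property. Let $\bar F(M,s)$ be convex and elliptic in $M$ and Borel in $s$, and let it satisfy (4.1) with $0<\varepsilon\le\varepsilon_2$. Let $|\nu|=1$, and let $u\in W^{2,n}_{\rm loc}(B_1)$ satisfy*
$$\bar F(D^2u,x\cdot\nu)=g,\qquad|u|\le\varepsilon,\qquad\|g\|_{2n,r}\le\varepsilon r^\beta\quad(0<r\le1).$$
*Then $\inf_{\ell\ \mathrm{affine}}\|u-\ell\|_{L^\infty(B_r)}\le Cr^2$ for $0<r\le1$.*

*Proof.* We argue by contradiction along a sequence with $\varepsilon\to0$, usually suppressing its index $j$. Rotate by rotations tending to the identity, and increase $\varepsilon$ by $o(1)$. We may then assume that $\nu$ is fixed, and we choose coordinates with $\nu=e_n$.

Let $\rho\le1/16$ be a small constant depending on $n,\lambda,\Lambda,\beta$, and put $r_k=\rho^k/2$. Constants depend on $\rho$ only when written $C_\rho$.

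*Step 1: model solutions.* For $p$ with $F_0(P)=0$, let $\hat p=p+\zeta(x_n)$, where
$$\bar F(P+\zeta''(s)\,e_n\otimes e_n,\,s)=0,\qquad\zeta(0)=\zeta'(0)=0.$$
Ellipticity determines $\zeta''$ and gives $|\zeta''|\le C\varepsilon(1+|P|)$. Every solution of $\bar F(D^2h,x_n)=0$ that is a quadratic polynomial plus a $C^{1,1}$ function of $x_n$ has this form. Set
$$E_k=\sqrt\varepsilon\,r_k^\beta+\inf_p r_k^{-2}\|u-\hat p\|_{L^\infty(B_{r_k})},$$
and choose $p_k$ with $|u-\hat p_k|\le E_kr_k^2$ in $B_{r_k}$. Then
$$E_0+|P_0|\le C\sqrt\varepsilon,\qquad E_{k+1}\le\rho^{-2}E_k,\qquad|P_{k+1}-P_k|\le C_\rho E_k.\tag{5.1}$$
For the last bound, second differences of $\hat p_{k+1}-\hat p_k$ control every entry except the $(n,n)$ entry. That entry is then controlled by ellipticity, since $F_0(P_k)=F_0(P_{k+1})=0$. The bound on $P_0$ follows in the same way, by comparison with $p=0$.

If $|P_k|\le n+1$ and $E_k\le1$, Lemma 2.3 gives, for small $\rho$,
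$$E_{k+1}\le(C\rho^{\bar\alpha}+\rho^\beta)E_k+C_\rho\varepsilon\le\tfrac12E_k+C_\rho\varepsilon.$$
Thus $E_k=o(1)$ uniformly, up to and including the first index at which $|P_k|\ge n+1$. If there is no such index, the conclusion of the proposition holds. We may therefore assume that it exists along the whole sequence. From now on we consider only indices up to that one.

*Step 2: tangential second derivatives almost increase.* Fix a unit vector $e\perp e_n$. Suppose $h\in W^{2,n}_{\rm loc}(B_r)$ solves $\bar F(D^2h,x_n)=0$, and let $s=\operatorname{ess\,inf}_{B_{r/4}}h_{ee}$.

By convexity, the second difference quotients of $h$ in the direction $e$ are supersolutions of $\mathcal M^-=0$. They converge to $h_{ee}$ in $L^n_{\rm loc}$. They are also at least $s$ on each compact subset of $B_{r/4}$ once the step is small. The local maximum principle and the weak Harnack inequality therefore give, for every constant $a$,
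$$a-s\le C\|(a-h_{ee})^+\|_{q_0,r/2},\tag{5.2}$$
$$\|h_{ee}-s\|_{q_0,r/8}\le C\big(\operatorname{ess\,inf}_{B_{r/8}}h_{ee}-s\big).\tag{5.3}$$

Using (T3), solve $\bar F(D^2h_k,x_n)=0$ in $B_{r_k}$ with $h_k=u$ on the boundary. ABP and Lin's estimate give
$$\|D^2(u-h_k)\|_{q_0,r_k/2}\le C\varepsilon r_k^\beta,\qquad\|D^2(h_k-\hat p_k)\|_{q_0,r_k/2}\le CE_k.\tag{5.4}$$
Put $s_k(e)=\operatorname{ess\,inf}_{B_{r_k/4}}\partial_{ee}h_k$. From (5.2) and (5.4),
$$|s_k(e)-P_ke\cdot e|\le CE_k.\tag{5.5}$$

Apply (5.2) to $h_{k+1}$ with $a=\operatorname{ess\,inf}_{B_{r_k/8}}\partial_{ee}h_k$. By (5.4), $a\le s_{k+1}(e)+C_\rho\varepsilon r_k^\beta$. Inserting this in (5.3) for $h_k$, and using (5.4) once more, we obtain
$$\|u_{ee}-s_k(e)\|_{q_0,r_k/8}\le Cb_k(e),\qquad b_k(e):=s_{k+1}(e)-s_k(e)+C_\rho\varepsilon r_k^\beta\ge0.\tag{5.6}$$
By (5.5), uniformly in $k'\le k''$,
$$0\le\sum_{k'\le k<k''}b_k(e)=(P_{k''}-P_{k'})e\cdot e+o(1).\tag{5.7}$$

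*Step 3: choice of a scale.* For $i=1,\dots,n+1$, let $k_i$ be the first index with $|P_{k_i}|\ge i$. Along a subsequence, the restrictions of $P_{k_i}$ to $e_n^\perp$ converge to forms $Y_i$. By (5.1) and (5.7),
$$0\le Y_1\le\dots\le Y_{n+1}.$$
Their kernels are $n+1$ nested subspaces of $\mathbb R^{n-1}$. Hence $\ker Y_i=\ker Y_{i+1}=:K$ for some $i$.

Let $k'$ be the least index such that $|P_k|\ge i$ for $k'\le k\le k_{i+1}$. Then $k'\ge k_i$ and $|P_{k'}|\to i$. Let $I$ be the set of indices $k'\le k<k_{i+1}$. By (5.1),
$$\sum_{k\in I}E_k\ge c_\rho>0.\tag{5.8}$$

Let $\mathcal E$ consist of an orthonormal basis of $K$ together with the normalized sums of pairs of its elements. Put $b_k=\sum_{e\in\mathcal E}b_k(e)$. By (5.7) and the choice of $K$,
$$\omega:=\Big(\varepsilon+\sum_{k\in I}b_k\Big)^{1/2}\to0.$$
We claim that, for large $j$, some $k\in I$ satisfies
$$E_{k+1}>\tfrac12E_k\quad\text{and}\quad b_k\le\omega E_k.\tag{5.9}$$
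Otherwise (5.1) gives $E_{k+1}\le\frac12E_k+\rho^{-2}b_k/\omega$ throughout $I$. Summing, we get $\sum_IE_k\le2E_{k'}+2\rho^{-2}\omega\to0$, contrary to (5.8).

Fix such a $k=k(j)$. Along a subsequence $P_k\to P$, with $P\ne0$ and $F_0(P)=0$. By (5.7), the restriction of $P$ to $e_n^\perp$ is at least $Y_i\ge0$.

If $\ker P$ contained a vector outside $e_n^\perp$, then $P$ would be nonnegative, and ellipticity would give $F_0(P)>0$. So $\ker P\subset e_n^\perp$, and it follows that
$$\ker P\subset K.\tag{5.10}$$

*Step 4: blow-up at that scale.* Define
$$v_j(x)=\frac{(u-\hat p_k)(r_kx)}{E_kr_k^2},\qquad G_j(N,s)=\frac{\bar F\big(D^2\hat p_k(r_kse_n)+E_kN,\ r_ks\big)}{E_k}.$$
Then $|v_j|\le1$ in $B_1$ and $G_j(0,s)=0$. Also $G_j(D^2v_j,x_n)=g_j$, with $\|g_j\|_{2n,1}\le\sqrt\varepsilon$. By Lin's estimate, $D^2v_j$ is bounded in $L^{q_0}(B_{1/2})$.

By (5.5), (5.6) and (5.9), along a subsequence there is a constant matrix $N_0$ with $|N_0|\le C$ such that
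$$(D^2v_j-N_0)_K\to0\quad\text{in measure in }B_{1/8}.\tag{5.11}$$

Fix $A\in\partial F_0(P)$, and define $\xi_j(s)$ by
$$A_{nn}\xi_j''(s)=A:N_0-G_j(N_0,s),\qquad\xi_j(0)=\xi_j'(0)=0.$$
Then $|\xi_j''|\le C$. Recall that $D^2\hat p_k\to P$ uniformly and that $K\perp e_n$. Lemma 2.2 and (5.10) give, uniformly in $s$ and for bounded $N$,
$$\big|G_j(N+\xi_j''(s)\,e_n\otimes e_n,\,s)-A:N\big|\le o(1)+C|(N-N_0)_K|.\tag{5.12}$$

The functions $z_j=v_j-\xi_j(x_n)$ belong to $S(C+|g_j|)$. A subsequence converges locally uniformly to a function $z$ with $|z|\le C$. By (5.11) and (5.12), $A:D^2z_j\to0$ in measure in $B_{1/8}$. Lemma 2.1 shows that $A:D^2z=0$ there. Applying the same lemma with $A+e\otimes e$, for $e\in K$, gives $(D^2z-N_0)_K=0$.

Let $\pi$ be the quadratic Taylor polynomial of $z$ at $0$, so that $|z-\pi|\le C\rho^3$ in $B_\rho$. By (5.12), the function
$$U(x)=\hat p_k(x)+E_kr_k^2\big(\pi(x/r_k)+\xi_j(x_n/r_k)\big)$$
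satisfies $\bar F(D^2U,x_n)=o(E_k)$ uniformly. Adding a function of $x_n$ of size $o(E_k)x_n^2$ turns $U$ into a model solution. Therefore
$$E_{k+1}\le\big(\rho^\beta+C\rho+o(1)\big)E_k.$$
For small $\rho$ this contradicts (5.9). ∎

## 6. Proof of Theorem 1

Put
$$d=\frac{n(n+1)}2+1\ge2n,\qquad\theta=\frac1{4d},\qquad q=2n\Big(1+\frac1\theta\Big),\qquad\beta=\min(\alpha,\theta).$$
Choose $\varepsilon_0\le\min(\varepsilon_1,\varepsilon_2,1/4)$ small enough for (T3) with exponent $q$.

We may assume that $\tau=C_1(\|u\|_\infty+\kappa)$ is finite and positive, where $C_1$ is a large constant. Fix $x_0\in B_{1/2}$, and replace $u$ and $F$ by
$$\frac4\tau\big(u(x_0+x/2)-u(x_0)\big)\qquad\text{and}\qquad\frac1\tau F\big(\tau M,\ u(x_0)+\tau t/4,\ x_0\big).$$
For $C_1$ large, the new pair is $\varepsilon_0$-normalized and $m(1)\le1$. Also $|\nabla u(0)|\le\eta$, by (T3) applied to the original function. It suffices to prove
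$$\inf_{\ell\ \mathrm{affine}}\|u-\ell\|_{L^\infty(B_r)}\le Cr^2\qquad(0<r\le1).\tag{6.1}$$
Indeed, (6.1) bounds the second difference quotients of the original function at $x_0$ by $C\tau$.

Proposition 4.1 gives (6.1) for $r\ge r_1:=|\nabla u(0)|/\eta$. If $r_1=0$ we are done. Otherwise rescale by $r_1$, so that $|u|\le R$ in $B_1$ and $\nabla u(0)=\eta\nu$ with $|\nu|=1$.

By (T3), $\|u\|_{W^{2,q}(B_{1/2})}\le C$. Hence there is a fixed $r_*\in(0,1/2)$ such that
$$\nabla u\ne0\quad\text{and}\quad|u-\eta\,x\cdot\nu|\le C_2|x|^{3/2}\qquad\text{in }B_{r_*}.$$
Set $\bar F(M,s)=F(M,\eta s)$ and $g=\bar F(D^2u,x\cdot\nu)$. We claim that
$$\|g\|_{2n,r}\le Cr^\beta\qquad(r\le r_*).\tag{6.2}$$

Let $L=r^{-\theta}$ and $a=C_2r^{3/2}$, and put
$$W(M,t)=F(M,t-a)-F(M,t+a)\ge0,\qquad\omega(t)=\max_{|M|\le L}W(M,t).$$
By monotonicity and (4.1), a.e. in $B_r$,
$$|g|\le r^\alpha+\omega(\eta\,x\cdot\nu)+|D^2u|\,\chi_{\{|D^2u|>L\}}.$$
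The $\|\cdot\|_{2n,r}$ norm of the last term is at most $CL^{1-q/(2n)}r^{-1/2}=Cr^{1/2}$.

For the middle term, note that $\omega\le L$ and that $W(\cdot,t)$ is $1$-Lipschitz on a space of dimension $d-1$. Thus
$$\omega(t)^d\le C\int_{|M|\le2L}W(M,t)\,dM.$$
For $|M|\le2L$, monotonicity gives
$$\int_{\mathbb R}W(M,t)\,dt=2a\operatorname{osc}F(M,\cdot)\le CaL.$$
So $\int\omega^d\le CaL^d$, and
$$\|\omega(\eta\,x\cdot\nu)\|_{2n,r}\le\|\omega(\eta\,x\cdot\nu)\|_{d,r}\le C(a/r)^{1/d}L\le Cr^\theta.$$
This proves (6.2).

Finally, rescale by $r_*$ and divide by a large fixed constant. These operations preserve (4.1), and Proposition 5.1 then applies with $\varepsilon=\varepsilon_2$. It gives (6.1) at the remaining scales. ∎

## 7. Proof of Theorem 4

*Part 1.* Let $c$ be the middle eigenvalue of $A_2^{-1}A_1$ if $n=3$, and either eigenvalue if $n=2$. Then $\lambda/\Lambda\le c\le\Lambda/\lambda$. The matrix $cA_2-A_1$ has at most one positive and one negative eigenvalue. Hence
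$$cA_2-A_1=\tfrac12(\xi\otimes\zeta+\zeta\otimes\xi)$$
for vectors with $|\xi|,|\zeta|\le C$.

Put $\chi=\chi_{\{u<0\}}$. Since $D^2u=0$ a.e. on $\{u=0\}$,
$$A_1:D^2u+\chi\,u_{\xi\zeta}=\bar g\quad\text{a.e.},\qquad|\bar g|\le C|g|.\tag{7.1}$$
Differentiating in the direction $\xi$ shows that $w=u_\xi\in W^{1,2}_{\rm loc}$ solves
$$\operatorname{div}\big((A_1+\chi\,\xi\otimes\zeta)\nabla w\big)=\operatorname{div}(\bar g\,\xi).$$
The coefficient matrix is bounded, and its symmetric part is $A_1$ or $cA_2$.

The De Giorgi–Nash theorem and the Caccioppoli inequality give $\int_{B_r(x)}|\nabla w|^2\le Cr^{n-2+2\gamma}$ locally, for some $\gamma=\gamma(\lambda,\Lambda)\in(0,1)$. By (7.1), $A_1:D^2u$ satisfies the same bound. The Morrey–Campanato estimate for constant-coefficient equations gives $u\in C^{1,\gamma}_{\rm loc}$.

*Parts 2 and 3.* Write $x=(y,z)\in\mathbb R^m\times\mathbb R^m$, with $m=1$ or $m=2$. For $k\ge1$, let $h_k$ be a positive harmonic function in $\{|z|<k|y|\}$ that vanishes on the boundary, depends only on $(|y|,|z|)$, and is homogeneous of degree $\mu(k)>0$. Define
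$$u(y,z)=h_k(y,kz)\ \text{ for }|z|\le|y|,\qquad u(y,z)=-u(z,y)\ \text{ otherwise.}$$
In the variables $(|y|,|z|)$ this is an odd reflection across the diagonal. So $u$ is $C^{1,1}$ away from the origin, and $u\in W^{2,n}_{\rm loc}$ when $\mu(k)>1$. It solves (1.2) with $g=0$ and the operators
$$\Delta_y+k^{-2}\Delta_z\qquad\text{and}\qquad k^{-2}\Delta_y+\Delta_z.$$

For $m=1$ we have $\mu(k)=\pi/(2\arctan k)$, which lies in $(1,2)$ for every $k>1$. This proves part 2.

For $m=2$ these are the profiles of [FR, §2.2–2.3]. It is shown there that $\mu$ decreases continuously and strictly from $\mu(1)=2$ to $0$. Let $\mu(k_*)=1$. For $1<k<k_*$ the operators have ellipticity constants $k_*^{-2}$ and $1$, while $\mu(k)\downarrow1$ as $k\uparrow k_*$. This proves part 3. ∎
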